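\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\def\R{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\G{\mathbb{G}}
\def\fg{\mathfrak{g}}
\def\cH{\mathscr{H}}
\def\cM{\mathscr{M}}
\def\cF{\mathscr{F}}
\def\cL{\mathscr{L}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\lec{\lesssim}
\def\gec{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Density one in Carnot groups]{Density one and rectifiability for the Carnot--Carath\'eodory distance}
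\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the unit density conjecture in dimensions $s\leq 2$ for the Carnot--Carath\'eodory distance of every Carnot group: if a set of positive finite $\cH^{s}$-measure has lower density close enough to $1$ almost everywhere, then $s$ is an integer and the set is rectifiable. We prove it in all dimensions for free Carnot groups of any rank and step, and for groups whose complete geodesics do not branch.

One ingredient holds in every metric space. A set of lower density close to $1$ contains a bi-Lipschitz piece of $\R^n$ as soon as a single ball is mapped almost isometrically into $\R^{n}$ by a $1$-Lipschitz map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rectifiable subsets of Euclidean space can be recognized from the measure of small balls alone. A set $E$ in a metric space is {\it $n$-rectifiable} if $\cH^{n}$-almost all of it is covered by countably many Lipschitz images of subsets of $\R^{n}$. Its {\it lower $s$-density} at $x$ is
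\[
\Theta_{*}^{s}(E,x)=\liminf_{r\to 0}\frac{\cH^{s}(E\cap B(x,r))}{(2r)^{s}},
\]
and we write $\Theta^{s}(E,x)$ when the limit exists. Suppose $E\subseteq\R^N$, $0<\cH^{s}(E)<\infty$ and
\begin{equation}\label{e:one}
\Theta^{s}(E,x)=1\quad\mbox{for $\cH^{s}$-a.e. }x\in E.
\end{equation}
Then $s$ is an integer and $E$ is $s$-rectifiable, by work of Besicovitch \cite{Bes}, Marstrand \cite{Mar61,Mar64} and Mattila \cite{Mat}. Preiss \cite{Pre} showed that a lower density close to $1$ is enough.

Kirchheim \cite{Kir} proved that rectifiable sets satisfy \eqref{e:one} in every metric space. The converse is known as the unit density conjecture. It holds for $s=1$ by Preiss and Ti\v{s}er \cite{PT}, although the mere existence of the density does not suffice, as Bate \cite{Bat} showed. For $s>1$ the known results depend on the shape of the balls. Wilson \cite{Wil} treated strictly convex norms on $\R^N$. Julia and Merlo \cite{JM} proved the conjecture in homogeneous groups with a smooth-box norm. Their method also applies to the Kor\'anyi norm, but they point out that it does not work for the Carnot--Carath\'eodory distance, even in the Heisenberg group. For that distance, the work of Rigot \cite{Rig} together with \cite[Proposition 6.1]{HL23} rules out sets of the top dimension in non-abelian groups.

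Here we study the Carnot--Carath\'eodory distance in groups of arbitrary step. See Section \ref{s:notation} for the definitions.

\begin{theorem}\label{t:main}
Let $\G$ be a sub-Riemannian Carnot group of step $k\geq 2$, with Lie algebra $\fg=V_1\oplus\dots\oplus V_k$, and let $s>0$. Assume one of the following.
\begin{enumerate}[(a)]
\item $s<2+\frac{1}{k-1}$.
\item Every element of $[\fg,\fg]$ that commutes with some nonzero vector of $V_1$ is central.
\item Two complete geodesics of $\G$ that agree on an interval are equal.
\end{enumerate}
Then there is $\sigma=\sigma(\G,s)<1$ with the following property. If $E\subseteq\G$ is $\cH^s$-measurable, $0<\cH^{s}(E)<\infty$ and $\Theta^{s}_{*}(E,x)\geq\sigma$ for $\cH^{s}$-a.e. $x\in E$, then $s$ is the dimension of an abelian subspace of $V_{1}$ and $E$ is $s$-rectifiable.
\end{theorem}

By (a) and Kirchheim's theorem, density one characterizes $2$-rectifiable sets in every Carnot group. Condition (b) holds in step two. It also holds in all free Carnot groups, since in a free Lie algebra the bracket with a generator is injective in degrees at least two. Thus in a non-abelian free Carnot group, the only sets satisfying \eqref{e:one} with $s>0$ are the $1$-rectifiable ones. Cases (a) and (b) require no regularity of geodesics, which in Carnot groups can be non-smooth and can branch \cite{RSS}.

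The proof passes to manifolds.

\begin{corollary}\label{c:manifold}
Let $M$ be an equiregular sub-Riemannian manifold. Assume that $0<s\leq 2$, or that each tangent group of $M$ satisfies (b) or (c). If $E\subseteq M$ is $\cH^s$-measurable, $0<\cH^s(E)<\infty$ and \eqref{e:one} holds, then $s$ is an integer and $E$ is $s$-rectifiable.
\end{corollary}

Only a lower bound on the density is assumed because the matching upper bound is automatic: near almost every point, a small set $S$ has measure at most about $(\diam S)^{s}$. Blow-ups of $E$ are therefore uniform measures for which balls are isodiametric. In Euclidean space one shows that all such measures are flat. We will only find one flat blow-up. The next result shows that this is enough, and it has nothing to do with groups.

\begin{theorem}\label{t:chart}
For each $n\geq1$ there is $\ve>0$ so that the following holds. Let $\nu$ be a Borel measure on a metric space, let $F\subseteq B(x_{0},10)$ be a compact set containing $x_{0}$, and let $P:B(x_0,10)\to\R^{n}$ be $1$-Lipschitz. Suppose that
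\begin{enumerate}[(i)]
\item $\nu(B(x,r))\geq(1-\ve)(2r)^{n}$ for $x\in F$ and $0<r\leq 10$,
\item $\nu(S)\leq(1+\ve)(\diam S)^{n}$ for all Borel sets $S\subseteq F$,
\item $\nu(B(x_{0},10)\setminus F)\leq\ve$,
\item $|Px-Py|\geq d(x,y)-\ve$ for $x,y\in F$.
\end{enumerate}
Then $P$ is bi-Lipschitz on a compact subset of $F$ whose image has positive Lebesgue measure.
\end{theorem}

Note that (iv) says nothing below scale $\ve$. We prove Theorem \ref{t:chart} by showing that wherever $P$ first contracts, the projected measure gains mass over Lebesgue measure. There is very little mass to gain.

The search for a flat blow-up starts from the reflection lemma of Marstrand and Mattila, which here says that a geodesic between two points of the support can be doubled in length. Doubling at a randomly chosen end produces long arithmetic progressions, and in the limit lines. The main difficulty is to make these lines point in a new direction. For this we use the theorems of Hakavuori and Le Donne \cite{HL16,HL23} on corners and blow-ups of geodesics, cutting corners at many places at once. That argument needs the support to commute with the directions already found, and this is the only place where (a), (b) or (c) is used.

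We have not been able to remove these hypotheses. The conjecture for $s\geq 2+\frac{1}{k-1}$ in groups satisfying neither (b) nor (c) is not settled here. It would follow from Lemma \ref{l:commute} for those groups.

\section{Notation}\label{s:notation}

The notation $a\lec b$ means $a\leq Cb$ with $C$ independent of the parameters being varied, and $a\sim b$ means that also $b\lec a$. Balls $B(x,r)$ are closed. Hausdorff measure is defined using the sums $\sum(\diam S_i)^s$, with no normalizing constant.

A Carnot group $\G$ is a simply connected Lie group whose Lie algebra is $\fg=V_{1}\oplus\dots\oplus V_{k}$, with $[V_{1},V_{j}]=V_{j+1}$ and $V_{k+1}=0$. A Euclidean norm on $V_{1}$ determines the left-invariant Carnot--Carath\'eodory distance $d$, which is proper and geodesic. We write $e$ for the identity, $|g|=d(e,g)$, and $\delta_{r}$ for the dilations. If $Y_j$ is the $V_j$-component of $Y\in\fg$, then
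\begin{equation}\label{e:ballbox}
|\exp Y|\sim\max_{j}|Y_{j}|^{1/j}.
\end{equation}
The map $\pi(\exp Y)=Y_{1}$ is a $1$-Lipschitz homomorphism onto $V_1$, and $|g|=|\pi g|$ only if $g\in\exp V_{1}$. For a subspace $A\subseteq V_{1}$, let $C(A)$ be the centralizer of $\exp A$. It is a closed subgroup preserved by dilations. We write $C(w)$ for $C(\R w)$.

A {\it geodesic} is an isometric embedding of an interval, and it is {\it complete} if the interval is $\R$. A {\it line} is a curve $t\mapsto x\exp(tu)$ with $u\in V_{1}$ a unit vector. The {\it tangents} of a geodesic $\gamma$ at an interior time $t$ are the locally uniform limits of $\tau\mapsto\delta_{1/r}(\gamma(t)^{-1}\gamma(t+r\tau))$ along sequences $r\to0$. For unit vectors $u,v\in V_{1}$ we set
\[
\Delta(u,v)=d(\exp(-u),\exp(-v)).
\]

\section{Geodesics and isodiametric measures}

We collect here the facts about geodesics and about blow-ups that are needed for Theorem \ref{t:main}.

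\begin{theorem}[Hakavuori, Le Donne]\label{t:HL}
Let $\G$ be a sub-Riemannian Carnot group of step $k$.
\begin{enumerate}
\item {\rm\cite{HL16}} If $u\neq v$ are unit vectors of $V_{1}$, then $|\exp u\exp v|<2$.
\item {\rm\cite[Theorem 1.1]{HL23}} Every $k$ times iterated tangent of a geodesic is a line.
\end{enumerate}
\end{theorem}

By compactness, (1) gives for each $\alpha>0$ a number $c(\alpha)\in(0,1)$ so that
\begin{equation}\label{e:corner}
|\exp u\exp v|\leq 2-c(\alpha)\quad\mbox{whenever }\Delta(u,v)\geq\alpha.
\end{equation}

Say that a complete geodesic $\gamma$ is {\it $\eta$-straight at $(t,r)$, with direction $u$}, if $u\in V_1$ is a unit vector and
\[
d(\gamma(t+\tau),\gamma(t)\exp(\tau u))<\eta r\quad\mbox{for }|\tau|\leq r.
\]
The next lemma holds at every time $t$, not only at almost every time. Its proof is a recurrence argument in the manner of Furstenberg \cite{Fur}.

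\begin{lemma}\label{l:straight}
For each $\eta>0$ there is $K(\eta)\geq 1$ with the following property. For every complete geodesic $\gamma$, $t\in\R$ and $r>0$, the number of integers $0\leq j<K(\eta)$ for which $\gamma$ is not $\eta$-straight at $(t,2^{-j}r)$ is less than $\eta K(\eta)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the compact space of complete geodesics with $\gamma(0)=e$, and let $(T\gamma)(\tau)=\delta_{2}\gamma(\tau/2)$. Those that are not $\eta$-straight at $(0,1)$ form a closed set $\Gamma_{0}$. If the lemma fails, then for each $K$ there is $\gamma_{K}\in\Gamma$ so that the average of the point masses at $T^{j}\gamma_{K}$, $0\leq j<K$, gives $\Gamma_{0}$ measure at least $\eta$. A weak limit of these averages is $T$-invariant and charges $\Gamma_{0}$. By Poincar\'e recurrence, some $\gamma\in\Gamma_{0}$ is a tangent of itself at $0$. It is then an iterated tangent of itself of every order, hence a line. This contradicts $\gamma\in\Gamma_0$.
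\end{proof}

The following is a form of \cite[Proposition 6.1]{HL23}, where the underlying trick is credited to Berestovskii. We give the short proof.

\begin{lemma}\label{l:central}
If $g\neq e$ is central and $\pi g=0$, then $|gh|<|g|+|h|$ for all $h\neq e$.
\end{lemma}

\begin{proof}
Cut a geodesic from $e$ to $h$ at an interior point of Pansu differentiability, with derivative $v$. This gives $h=h_{1}h_{2}$. Since $\pi g=0$, we can cut a geodesic from $e$ to $g$ at a point where the derivative is some $u\neq v$. This gives $g=g_{1}g_{2}$. As $g$ is central, $gh=h_{1}g_{2}g_{1}h_{2}$. The four arcs, translated and joined in this order, form a curve of length $|g|+|h|$. Its tangent at $h_{1}$ is a corner, so it is not a geodesic.
\end{proof}

We now turn to measures. Fix $s>0$.

\begin{definition}
Let $\cM$ be the set of Radon measures $\mu$ on $\G$ with $e\in\supp\mu$ such that
\begin{enumerate}
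\item $\mu(B(x,r))=(2r)^{s}$ for all $x\in\supp\mu$ and $r>0$,
\item $\mu(S)\leq(\diam S)^{s}$ for all Borel sets $S$.
\end{enumerate}
For $x\in\supp\mu$ and $r>0$, let $\mu_{x,r}(S)=r^{-s}\mu(x\delta_{r}S)$. An {\it invariant family} is a nonempty weakly closed subset of $\cM$ that is preserved by all the maps $\mu\mapsto\mu_{x,r}$.
\end{definition}

We always write $X=\supp\mu$. The set $\cM$ is weakly compact, and by (1) the supports of a convergent sequence converge locally in the Hausdorff sense. Hence the closure of $\{\mu_{x,r}\}$ is an invariant family for each $\mu\in\cM$. By Zorn's lemma, every invariant family contains a minimal one. If a closed property is preserved by the maps $\mu\mapsto\mu_{x,r}$ and holds for one member of a minimal family, then it holds for all of them.

Here is the metric version of the reflection lemma from \cite{Mar61,Mat}. Compare also \cite[Section 3]{Rig}.

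\begin{lemma}\label{l:reflect}
Let $\mu\in\cM$ and $x,y\in X$ with $r=d(x,y)>0$. There is $z\in X$ with $d(y,z)=r$ and $d(x,z)=2r$.
\end{lemma}

\begin{proof}
Otherwise the maximum of $d(x,\cdot)$ on $X\cap B(y,r)$ is less than $2r$. For small $\eta>0$, the disjoint union of $X\cap B(y,r-\eta)$ and $B(x,\eta/2)$ then has diameter at most $2(r-\eta)$. Its measure is $(2(r-\eta))^{s}+\eta^{s}$, which is too large.
\end{proof}

So a geodesic defined on $[a,b]$ with endpoints in $X$ can be {\it doubled}: it extends to a geodesic on $[a,2b-a]$, or on $[2a-b,b]$, with endpoints in $X$. The extension need not be unique and need not lie in $X$.

\section{Proof of Theorem \ref{t:main}}

Most of this section is spent on the following statement.

\begin{proposition}\label{p:flat}
Assume (a), (b) or (c). Every invariant family contains a measure whose support is $\exp A$, where $A\subseteq V_{1}$ is an abelian subspace of dimension $s$.
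\end{proposition}

We first explain how it combines with Theorem \ref{t:chart}. We use the density theorems \cite[2.10.17--19]{Fed}: if $E$ is $\cH^s$-measurable and $\cH^{s}(E)<\infty$, then $E$ has $s$-density zero at almost every point outside $E$, and for almost every $x\in E$,
\begin{equation}\label{e:upper}
\lim_{r\to0}\ \sup\left\{\frac{\cH^{s}(E\cap S)}{(\diam S)^{s}}:x\in S,\ 0<\diam S<r\right\}\leq1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that for each $j$ there is a counterexample $E_{j}$ with $\sigma=1-1/j$. If $V_1$ has an abelian subspace of dimension $s$, replace $E_j$ by its purely unrectifiable part, which has the same lower density almost everywhere. Let $\nu_{j}=\cH^{s}|_{E_{j}}$. By \eqref{e:upper} and Egorov's theorem, there are a compact set $F_{j}\subseteq E_{j}$ of positive measure and $r_{j}>0$ so that
\[
\nu_{j}(B(x,r))\geq(1-2/j)(2r)^{s},\qquad \nu_{j}(S)\leq(1+1/j)(\diam S)^{s}
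\]
whenever $x\in F_{j}$, $S$ meets $F_j$, and $r,\diam S\leq r_{j}$. Translate and dilate about a point of $F_{j}$ where $E_j\setminus F_j$ has density zero. We may then assume that $e\in F_{j}$, that $r_{j}\to\infty$, and that $\nu_{j}(B(e,R)\setminus F_{j})\to0$ for every $R$. Along a subsequence, $\nu_{j}$ converges to some $\mu\in\cM$ and $F_{j}$ converges locally to $\supp\mu$.

Each $\mu_{x,r}$ is a limit of the same kind, after translating and dilating the $E_{j}$ again. By Proposition \ref{p:flat} and a diagonal argument, we may therefore assume that $\supp\mu=\exp A$ with $A$ abelian of dimension $s$. In particular, the $E_j$ are purely unrectifiable. Let $P$ be $\pi$ followed by the orthogonal projection onto $A$. This map is $1$-Lipschitz on $\G$ and isometric on $\exp A$. For large $j$, Theorem \ref{t:chart} applies to $\nu_j$ and $F_{j}\cap B(e,10)$. It gives a rectifiable subset of $E_{j}$ of positive measure, a contradiction.
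\end{proof}

\begin{proof}[Proof of Corollary \ref{c:manifold}]
If the conclusion fails, we may assume that $s$ is not an integer or that $E$ is purely unrectifiable. Choose a compact $F\subseteq E$ of positive measure on which \eqref{e:one} and \eqref{e:upper} hold uniformly, and a point $x\in F$ where $E\setminus F$ has density zero. Privileged coordinates identify a neighbourhood of $x$ with an open subset of the tangent group $\G$. Under dilation, a rescaled orthonormal horizontal frame converges locally uniformly to a left-invariant one, and the rescaled distances converge locally uniformly to $d$, see \cite{Bel}. So a blow-up of $\cH^s|_E$ at $x$ lies in $\cM$, and we argue as above. The only change is that the smooth map $P$ is now $(1+o(1))$-Lipschitz on bounded sets, by the convergence of the frames. We divide it by its Lipschitz constant.
\end{proof}

For the rest of the section, fix a minimal invariant family $\cF$. Let $A$ be maximal among the abelian subspaces of $V_{1}$ such that
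\[
X\exp A=X\quad\mbox{for all }\mu\in\cF.
\]
We do not yet exclude $A=0$. Note that $\exp A\subseteq X$. Our aim is to show that equality holds.

\subsection{The support commutes with $A$}

\begin{lemma}\label{l:commute}
Assume (a), (b) or (c). Then $X\subseteq C(A)$ for all $\mu\in\cF$.
\end{lemma}

Fix a unit vector $w\in A$ and put $w_{t}=\exp(tw)$. We need to show that $X\subseteq C(w)$. For $Y\in\fg$,
\begin{equation}\label{e:shear}
w_{-t}(\exp Y)w_{t}=\exp Y(t),\qquad Y(t)=\sum_{i\geq0}\frac{(-t)^i}{i!}(\ad w)^iY.
\end{equation}
The component $Y_{j}(t)$ is a polynomial of degree at most $j-1$.

\begin{proof}[Proof in case (a)]
We count near-intersections of lines, as in C\'ordoba's argument for the Kakeya problem \cite{Cor}. If the claim fails, then by minimality no support lies in $C(w)$. Since $\cF$ is compact, there is a compact set $\Omega\subseteq\G\setminus C(w)$ that meets the support of every member of $\cF$. Fix $\mu\in\cF$ and a large integer $T$, and put $\beta=k/(k-1)$.

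For two lines $c(t)=pw_{t}$ and $c'(t)=p'w_{t}$, let $D(c,c')$ be the maximum of $d(c(t),c'(t))$ over $[0,T]$. If $D=D(c,c')>0$, then for $\rho>0$,
\begin{equation}\label{e:sublevel}
\#\{t\in\bZ\cap[0,T]:d(c(t),c'(t))\leq\rho\}\lec1+T(\rho/D)^{\beta}.
\end{equation}
To see this, we may assume that $\rho/D$ is small. Apply \eqref{e:ballbox} and \eqref{e:shear} with $\exp Y=p^{-1}p'$. Some coordinate of some $Y_j(t)$ has maximum modulus $\gec D^{j}$ on $[0,T]$, and has modulus $\lec\rho^{j}$ at the times being counted. If $j=1$, it is constant and there are no such times. Otherwise, by the Remez inequality, these times lie in at most $k$ intervals of total length $\lec T(\rho/D)^{j/(j-1)}$. This proves \eqref{e:sublevel}.

For each integer $0\leq i\leq T$ we have $w_i\in X$, so there is $q_{i}\in\Omega$ with $w_{i}q_{i}\in X$. Put $q_{i}'=q_{i}w_{-\langle\pi q_{i},w\rangle}$ and
\[
c_{i}(t)=w_{i}q_{i}'w_{t-i}\in X.
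\]
Then $\langle\pi c_{i}(t),w\rangle=t$ and $d(c_{i}(i),w_{i})\lec1$. The $q_{i}'$ stay in a fixed compact set disjoint from $C(w)$. Hence $\log(w_{-t}c_i(t))$ is a polynomial in $t-i$ with bounded coefficients, and its linear coefficient has norm $\gec1$. Let $R_{i}$ be the $D$-distance from $c_{i}$ to the line $t\mapsto w_{t}$. By \eqref{e:ballbox} and Markov's inequality for polynomials,
\[
T^{1/k}\lec R_{i}\lec T^{1/\beta}.
\]
Choose $R$ and a set $I$ of $\gec T/\log T$ indices with $R\leq R_{i}\leq2R$ for $i\in I$.

Fix $i\in I$ and $\rho\geq1$. If $D(c_{i},c_{l})\leq\rho$, then $d(c_{i}(l),w_{l})\lec\rho$. By \eqref{e:sublevel} and $R^{\beta}\lec T$, there are $\lec T(\rho/R)^{\beta}$ such $l$. Let $N$ be the number of triples $(i,l,t)$ with $i,l\in I$, $t\in\bZ\cap[0,T]$ and $d(c_{i}(t),c_{l}(t))<1$. A pair $(i,l)$ with $1+D(c_{i},c_{l})\sim\rho$ contributes $\lec T\rho^{-\beta}$ triples, again by \eqref{e:sublevel}. Summing over dyadic $\rho\lec R$,
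\[
N\lec(\#I)\,T^{2}R^{-\beta}\log T.
\]

The points $c_{i}(t)$ lie in $X$ and within $2R$ of $\{w_{t}:0\leq t\leq T\}$. Since $\mu$ is uniform, they can be split into $\lec TR^{s-1}$ sets of diameter less than $1$. Points in the same set have the same integer time $t$. By Cauchy--Schwarz,
\[
(T\#I)^{2}\lec TR^{s-1}N.
\]
Thus $R^{1+\beta-s}\lec(\log T)^{2}$. As $R\gec T^{1/k}$, letting $T\to\infty$ gives $s\geq1+\beta=2+\frac1{k-1}$, contrary to (a).
\end{proof}

\begin{proof}[Proof in case (b)]
We use the shearing of nearby orbits, familiar from the work of Ratner \cite{Rat}. Suppose $\exp Y\in X\setminus C(w)$, and let $R=R(t)=|\exp Y(t)|$. Then $R\to\infty$ and $R/t\to0$ as $t\to\infty$. By \eqref{e:shear}, the point $\delta_{1/R}\exp Y(t)$ lies in the support of $\mu_{w_{t},R}$. A limit of these points is a point $g$ in the support of a member of $\cF$, with $|g|=1$ and $\pi g=0$. For large $t$,
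\[
R^{-j}|[w,Y_{j}(t)]|=R^{-j}|Y_{j+1}'(t)|\lec R^{-j}|Y_{j+1}(t)|/t\lec R/t.
\]
Hence $g\in C(w)$, and $g$ is central by (b). Lemma \ref{l:reflect}, applied to the pair $e,g$, now contradicts Lemma \ref{l:central}.
\end{proof}

\begin{proof}[Proof in case (c)]
Fix $\mu\in\cF$. Repeated doubling extends any geodesic with endpoints in $X$ to a complete one. So by (c), the point $z$ in Lemma \ref{l:reflect} is unique. Call it $S_{y}x$, and put $S_yy=y$. Then $S_{y}$ is an involution of $X$, and $S_yx$ is continuous in $(x,y)$.

We claim that $S_{y}$ preserves $\mu$. It suffices to show that $\int g\,d\mu\leq0$ for each $g\in C_{c}(X\setminus\{y\})$ with $g\circ S_{y}=-g$. Let $J\subseteq(0,\infty)$ be a compact interval whose interior contains the values of $d(y,\cdot)$ on $\supp g$. For $r\in J$ and small $t>0$, let
\[
U_{r,t}=\{x\in X:d(y,x)\leq r+tg(x)\}.
\]
If $x,x'\in U_{r,t}$ and $d(x,x')>2r$, then by compactness $d(x',S_{y}x)=o(1)$ as $t\to0$, so $g(x)+g(x')=o(1)$. Hence $\diam U_{r,t}\leq2r+o(t)$ uniformly in $r$. The claim follows from
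\[
t\int g\,d\mu=\int_{J}\big(\mu(U_{r,t})-(2r)^{s}\big)\,dr\leq o(t).
\]

It follows that $\Phi(x,y)=(y,S_{y}x)$ is a bijection preserving $\mu\times\mu$. For $r=d(x,y)>0$, let $\gamma$ be a complete geodesic with $\gamma(0)=x$ and $\gamma(r)=y$. By (c), $\Phi^{i}(x,y)=(\gamma(ir),\gamma(ir+r))$. Put
\[
f_{m}(x,y)=1-\frac{|\pi\gamma(mr)-\pi\gamma(0)|}{mr}\in[0,1].
\]
The triangle inequality gives $f_{m}\geq\frac1m\sum_{i=0}^{m-1}f_{1}\circ\Phi^{i}$. Let $W_{R}$ be the set of pairs in $X\times X$ with $|x|\leq R$ and $0<d(x,y)\leq1$. It has measure $(4R)^s$, and
\[
\int_{W_{R}}f_{m}\geq\int_{W_{R-m}}f_{1}.
\]
By Lemma \ref{l:straight}, the average of $f_{2^{j}}$ over $0\leq j<K(\eta)$ is at most $2\eta$. So the mean of $f_{1}$ on $W_{R}$ tends to $0$ as $R\to\infty$. There are thus balls $B$ of radius $\frac12$ centered on $X$ for which $\int_{B\times B}f_{1}$ is arbitrarily small.

Passing to a limit and then blowing up at $e$, we find a member of $\cF$ on whose support $\pi$ is an isometry. By minimality, this holds for all members. Then $x^{-1}y\in\exp V_{1}$ for all $x,y\in X$. In particular $X\subseteq\exp V_1$, and by the Baker--Campbell--Hausdorff formula any two points of $X$ commute. Since $\exp A\subseteq X$, we are done.
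\end{proof}

\subsection{Geodesics that stay transverse to $A$}

A complete geodesic can change direction. The next lemma shows that if it contains a shortest connection between two cosets of $\exp A$ in $X$, then no arc of it with endpoints in $X$ is nearly parallel to $A$.

\begin{lemma}\label{l:transverse}
There is $c_{0}=c_0(\G)>0$ so that the following holds. Let $\mu\in\cF$ and $x,y\in X$, and suppose
\begin{equation}\label{e:nearest}
r=d(x,y)=\dist(x,y\exp A)>0.
\end{equation}
Let $\gamma$ be a complete geodesic with $\gamma(0)=x$ and $\gamma(r)=y$, such that $\gamma^{-1}(X)$ is unbounded above. Then for all $a<b$ in $\gamma^{-1}(X)$ and all unit vectors $v\in A$,
\[
d\big(\gamma(a),\gamma(b)\exp((a-b)v)\big)\geq2c_{0}(b-a).
\]
\end{lemma}

\begin{proof}
Write $v_{t}=\exp(tv)$, and call the times in $\gamma^{-1}(X)$ {\it marked}. If $t_{0}\leq\dots\leq t_{m}$ are marked and $\tau_1+\dots+\tau_{m}=0$, then
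\begin{equation}\label{e:transfer}
\sum_{i=1}^{m}d\big(\gamma(t_{i-1}),\gamma(t_{i})v_{\tau_{i}}\big)\geq t_{m}-t_{0}.
\end{equation}
Indeed, the points of $X$ commute with $v_{t}$ by Lemma \ref{l:commute}. So the terms are the distances between consecutive points $\gamma(t_{i})v_{\tau_{1}+\dots+\tau_{i}}$, and these points lead from $\gamma(t_0)$ to $\gamma(t_m)$.

With the notation of \eqref{e:corner}, let $c_{1}=c(\frac12)$, $c_{2}=c(c_{1}/2)$ and $\eta=\frac14\min\{c_{1},c_{2}\}$. Suppose that $\gamma$ is $\eta$-straight at $(t,\rho)$ with direction $u$, and that $t'\leq t-\rho$. Going through $\gamma(t-\rho)$ and $\gamma(t)\exp(-\rho u)$, we get
\begin{align}
d(\gamma(t'),\gamma(t)v_{-\rho})&\leq t-t'+(\Delta(u,v)-1+\eta)\rho,\label{e:remove}\\
d(\gamma(t'),\gamma(t)v_{\rho})&\leq t-t'+(|\exp u\exp v|-1+\eta)\rho.\label{e:add}
\end{align}

Fix $0<\rho_{0}\leq r$, and let $t',t$ be marked, with $t'\geq r$ and $t-t'\geq r$. By Lemma \ref{l:straight}, there is $\rho\in[2^{-K(\eta)}\rho_{0},\rho_{0}]$ so that $\gamma$ is $\eta$-straight both at $(r,\rho)$ and at $(t,\rho)$. Let $u$ and $u'$ be the two directions. Comparing \eqref{e:nearest} with \eqref{e:remove} on $[0,r]$ gives $\Delta(u,v)\geq\frac12$. So by \eqref{e:add},
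\[
d(x,yv_{\rho})\leq r+(1-c_{1}+\eta)\rho.
\]
Apply \eqref{e:transfer} to the times $0,r,t',t$ with shifts $\rho,0,-\rho$, and estimate the last term by \eqref{e:remove}. This gives $\Delta(u',v)\geq c_{1}-2\eta\geq c_{1}/2$. Using \eqref{e:add} once more,
\begin{equation}\label{e:saving}
d(\gamma(t'),\gamma(t)v_{\rho})\leq t-t'+(1-c_{2}/2)\rho.
\end{equation}

There are infinitely many disjoint intervals $[t',t]$ of this kind to the right of $b$. Choose finitely many of them so that the sum $S$ of the corresponding numbers $\rho$ lies in $[b-a,b-a+\rho_{0}]$. Apply \eqref{e:transfer} with the shift $-S$ on $[a,b]$, the shift $\rho$ on each chosen interval, and no shift in between. By \eqref{e:saving},
\[
d(\gamma(a),\gamma(b)v_{-S})\geq b-a-(1-c_{2}/2)S.
\]
Letting $\rho_{0}\to0$ proves the lemma with $c_{0}=c_{2}/4$.
\end{proof}

\subsection{Finding a new direction}

Let $U$ be the compact set of unit vectors $u\in V_{1}$ such that $\Delta(u,v)\geq c_{0}$ for all unit vectors $v\in A$. It is disjoint from $A$. For $x\in X$, call $(x,R)$ {\it $\ve$-good} if there is $u\in U$ with
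\[
\dist(x\exp(tu),X)\leq\ve R\quad\mbox{for }|t|\leq R.
\]

\begin{lemma}\label{l:lines}
Suppose that no member of $\cF$ has support $\exp A$. For each $\ve>0$ there is $K$ so that, for all $\mu\in\cF$ and $x\in X$, the pair $(x,2^{j})$ is $\ve$-good for all but at most $\ve K$ of the integers $0\leq j<K$.
\end{lemma}

\begin{proof}
Choose $m$ with $2^{2-m}\leq\ve$. Let $\eta<4^{-m}$ be small depending on $m$, and let $K=K(\eta)$. There are points of $X\setminus x\exp A$ arbitrarily close to $x$, since otherwise a blow-up at $x$ would have support $\exp A$. Moving such a point within its coset, we find $y\in X$ satisfying \eqref{e:nearest} with $r\leq2^{-m}$.

We build a binary tree of geodesics. The root is a geodesic from $x$ to $y$, defined on $[0,r]$. The two children of a node are a doubling to the left and a doubling to the right. A node $\gamma$ of generation $n$ has length $2^{n}r$. Call it {\it straight} if, for some unit vector $u\in V_1$,
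\[
d(\gamma(t),x\exp(tu))<\eta2^{n}r\quad\mbox{on the domain of }\gamma.
\]
Let $p_{n}$ be the proportion of nodes of generation $n$ that are not straight. A uniformly random branch of the tree almost surely defines a complete geodesic. Hence by Lemma \ref{l:straight}, any $K$ consecutive $p_{n}$ have sum at most $\eta K$. All but at most $\sqrt{\eta}K\leq\ve K$ of them satisfy $p_n\leq\sqrt\eta<2^{-m}$.

For $0\leq j<K$, define $n\geq m$ by $2^{j}\leq2^{n}r<2^{j+1}$. It remains to show that $(x,2^{j})$ is $\ve$-good when $p_{n}<2^{-m}$. Dilate so that $2^{n}r=1$. Since $p_n<2^{-m}$, there is a node of generation $n-m$ all of whose $2^{m}$ descendants in generation $n$ are straight. If its domain is $[a,a+2^{-m}]$, which contains $0$, then theirs are
\[
[a-i2^{-m},\,a-i2^{-m}+1],\qquad0\leq i<2^{m}.
\]
Every $t\in[-1,1]$ is within $2^{-m}$ of an endpoint of one of these intervals, and the endpoints are mapped into $X$. The descendants agree on $[a,a+2^{-m}]$. Applying $\pi$, we see that their directions differ by at most $2^{m+2}\eta$. So if $u$ is one of these directions and $\eta$ is small,
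\[
\dist(x\exp(tu),X)\leq2^{1-m}\leq\ve/2\quad\mbox{for }|t|\leq1.
\]
Finally, every node extends by doubling to a geodesic as in Lemma \ref{l:transverse}. For a straight node of length $1$ with direction $u$, the left side in that lemma differs from $\Delta(u,v)$ by a quantity that tends to $0$ with $\eta$. Thus $u\in U$ if $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
If some $\mu\in\cF$ has support $\exp A$, then $\exp A$ is a Euclidean space of Hausdorff dimension $s$, and we are done. Suppose there is no such measure, and fix $\mu\in\cF$.

Let $\ve>0$. By Lemma \ref{l:lines} and Fubini's theorem, there is $j<K$ so that $(x,2^{j})$ fails to be $\ve$-good on at most an $\ve$-fraction of the measure of $B(e,2^{K})$. This ball contains $\gec2^{(K-j)s}$ disjoint balls of radius $2^{j}$ centered on $X$. In one of them the fraction is $\lec\ve$. Rescale that ball to $B(e,1)$ and let $\ve\to0$. We obtain $\mu'\in\cF$, with support $X'$, such that for every $x\in X'$ with $|x|<1$ there is $u\in U$ with
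\[
x\exp(tu)\in X'\quad\mbox{for }|t|\leq1.
\]

Cover $U$ by finitely many closed sets of diameter at most $1/i$. For each of them, the points $x$ that admit such a $u$ from this set form a closed set. By Baire's theorem, one of these closed sets contains $X'\cap B(x_{i},ir_{i})$ for some $x_{i}\in X'$ and $r_{i}\leq1/i$. Let $X''$ be the support of a limit of the measures $\mu'_{x_{i},r_{i}}$. Then $X''\exp(\R u)=X''$ for some $u\in U$.

By minimality, $X\exp(\R u)=X$ for all members of $\cF$. In particular $\exp(\R u)\subseteq X\subseteq C(A)$, so $A+\R u$ is abelian. Since $u\notin A$, this contradicts the maximality of $A$.
\end{proof}

\section{Proof of Theorem \ref{t:chart}}

\subsection{Conventions and the stopping scale}

Assume that $Px_{0}=0$. Let $\cL$ be Lebesgue measure on $\R^{n}$, normalized so that $\cL(B(0,r))=(2r)^{n}$. Let $\theta$ be the image under $P$ of $\nu|_{F}$, and let $\lambda$ be the image of $\nu|_{B(x_{0},10)\setminus F}$. Put
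\[
N=(n+1)(n+2)+n,\qquad m=4n(N+1).
\]
In this section $\delta>0$ denotes a small number depending on $n$, and $\ve$ is much smaller still. Implicit constants depend only on $n$.

Call a ball $B(y,r)\subseteq\R^{n}$ {\it bad} if one of the following holds.
\begin{enumerate}[(I)]
\item There are $x,x'\in F$ with $Px=y$, $d(x,x')\leq r$ and
\[d(x,x')-|Px-Px'|>\delta r.\]
\item $\lambda(B(y,r))>\sqrt{\ve}\,r^{n}$.
\end{enumerate}
By (iii) and (iv), bad balls have radius at most $\ve_{1}=\max\{\ve/\delta,\ve^{1/(2n)}\}$. As in the stopping-time constructions of David and Semmes \cite{DS}, we use a Lipschitz version of the bad scale:
\[
\rho(y)=\sup\{(r-\delta|y-y'|)^{+}:B(y',r)\mbox{ is bad}\},
\]
with $\sup\emptyset=0$. The function $\rho$ is $\delta$-Lipschitz and at most $\ve_{1}$, and $B(y,r)$ is not bad when $r>\rho(y)$.

\begin{lemma}\label{l:dense}
For $|y|\leq2$ we have $\dist(y,P(F))\leq\kappa\rho(y)$, where $\kappa\sim\delta^{1/(2n)}$.
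\end{lemma}

\begin{proof}
Suppose that $x\in F$, $|Px|\leq3$, $r\leq4$ and $\rho<r$ on $B(Px,r)$. We claim that every point of $B(Px,r)$ is at distance $\lec\delta^{1/(2n)}r$ from $P(F)$.

Let $S=F\cap B(x,r)$ and $h=\sqrt{\delta}\,r$. By (i) and the failure of (II), $\nu(S)\geq(1-\delta)(2r)^{n}$. By the failure of (I), $P$ decreases distances in $S$ by at most $2\delta r$. So (ii) gives
\[
f(z):=(2h)^{-n}\nu\big(S\cap P^{-1}B(z,h)\big)\leq(1+\ve)(1+\sqrt{\delta})^{n}.
\]
The function $f$ vanishes outside $B(Px,r+h)$, and $\int f\,d\cL=\nu(S)$. Hence its zero set in $B(Px,r)$ has measure $\lec\sqrt{\delta}\,r^{n}$. As $f$ vanishes wherever $\dist(\cdot,P(F))>h$, the claim follows.

Let $t=\dist(y,P(F))$. The claim with $x=x_{0}$ and $r=2$ shows that $t\leq1$. If $t>0$, apply it again with $|Px-y|=t$ and $r=2\max\{t,\rho(y)\}$. This gives $t\lec\delta^{1/(2n)}\max\{t,\rho(y)\}$, which proves the lemma.
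\end{proof}

On the compact set $F_{*}=\{x\in F:\rho(Px)=0\}$ we have $|Px-Px'|\geq(1-\delta)d(x,x')$. By Lemma \ref{l:dense}, $P(F_{*})$ contains all zeros of $\rho$ in $B(0,2)$. So it suffices to derive a contradiction from the assumption
\begin{equation}\label{e:contra}
\rho>0\quad\mbox{$\cL$-a.e. in }B(0,2).
\end{equation}

\subsection{A local lower bound for the mass}

The function $\rho/(100\delta)$ is $\frac1{100}$-Lipschitz. By the usual Whitney construction there are points $y_{i}$, with $\rho_{i}=\rho(y_{i})>0$ and $\ell_{i}=\rho_{i}/(100\delta)$, so that the balls $B(y_{i},\ell_{i})$ cover $\{\rho>0\}$ and the balls $B_{i}=B(y_{i},3\ell_{i})$ have bounded overlap. On $B_{i}$ we have $|\rho-\rho_{i}|\leq\frac{3}{100}\rho_{i}$. Take standard bump functions $g_{i}$ that equal $1$ on $B(y_{i},\ell_{i})$ and are supported in $B(y_{i},2\ell_{i})$. Put $\chi_{i}=g_{i}^{m}/\sum_{l}g_{l}^{m}$. This is a partition of unity on $\{\rho>0\}$, the function $\chi_{i}^{1/m}$ is $C/\ell_i$-Lipschitz, and
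\begin{equation}\label{e:chi}
|D^{\alpha}\chi_{i}|\lec\ell_{i}^{-|\alpha|}\chi_{i}^{1-|\alpha|/m}\quad\mbox{for }|\alpha|\leq m.
\end{equation}
From now on we keep only those $i$ for which $\supp\chi_{i}$ meets $B(0,1)$. For these, $B_{i}\subseteq B(0,1+\ve_{1}/\delta)$, so $\sum\ell_{i}^{n}\lec1$.

Fix a smooth nonincreasing function $\vp\geq0$ on $[0,\infty)$ that vanishes on $[1,\infty)$, has the form $b_0-b_1t^{2}$ with $b_1>0$ on $[0,\frac12]$, and satisfies $\int\vp(|z|)\,d\cL=1$. Let $r_{i}=8\rho_{i}$, $\vp_{i}(t)=r_{i}^{-n}\vp(t/r_{i})$, and
\[
v_{i}(y)=\int\vp_{i}(|y-z|)\,d\theta(z)-1.
\]

If $y\in B_{i}$ and $r\geq\rho_{i}$, then $F\cap P^{-1}B(y,r)$ has diameter at most $4r$. Otherwise (I) would give a point of $B(y,r)$ where $\rho>4r$. By (ii), $\theta(B(y,r))\lec r^{n}$. Therefore
\begin{equation}\label{e:smooth}
\theta(B_i)\lec\ell_i^n,\qquad|D^{\alpha}v_{i}|\lec\rho_{i}^{-|\alpha|}\ \mbox{ on }B_{i}\mbox{ for }|\alpha|\leq m.
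\end{equation}
Now let $x\in F$ with $Px\in B_{i}$. By (i), $\int\vp_{i}(d(x,z))\,d\nu(z)\geq1-\ve$. Since $B(Px,r_{i})$ is not bad, the complement of $F$ contributes $\lec\sqrt\ve$ to this integral. Thus
\begin{equation}\label{e:dent}
v_{i}(Px)\geq\int_{F}\big[\vp_{i}(|Px-Pz|)-\vp_{i}(d(x,z))\big]\,d\nu(z)-C\sqrt{\ve},
\end{equation}
and the integrand is nonnegative. So $v_{i}$ is a smooth function that is almost nonnegative on a rather dense set. The point of the next lemma is that the gaps in this set cost only a high power of $\delta$.

\begin{lemma}\label{l:local}
For each $i$,
\[
\int\chi_{i}\,d\theta-\int\chi_{i}\,d\cL\geq\frac14\int\chi_{i}v_{i}^{+}\,d\cL-C\delta^{N+1}\ell_{i}^{n}.
\]
\end{lemma}

\begin{proof}
Put $\omega=\delta^{N+1}$, so that $\kappa^{m/2}+\delta^{m}+\sqrt{\ve}\lec\omega$. Tile $\R^{n}$ by cubes of side $\sqrt{\kappa}\rho_{i}$, and let $Q$ be one that meets $\supp\chi_{i}$. Then $Q\subseteq B_i$. By \eqref{e:smooth}, \eqref{e:dent} and Taylor's theorem, there is a polynomial $p$ of degree less than $m$ with $|p-v_{i}|\lec\omega$ on $Q$ and $p\geq0$ on $Q\cap P(F)$. By Lemma \ref{l:dense}, the set $Q\cap P(F)$ is $C\kappa\rho_{i}$-dense in $Q$. All norms on polynomials of degree less than $m$ are equivalent, so
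\[
\sup_{Q}p^{-}\lec\kappa\rho_i\sup_Q|\nabla p|\lec\frac{\sqrt{\kappa}}{\cL(Q)}\int_{Q}|p|\,d\cL.
\]
Since $\kappa$ is small, this gives
\[
\int_{Q}v_{i}^{-}\,d\cL\lec\sqrt{\kappa}\int_{Q}v_{i}^{+}\,d\cL+\omega\cL(Q).
\]
The function $\chi_{i}^{1/m}$ varies by $\lec\delta$ on $Q$, so $\sup_{Q}\chi_{i}\lec\inf_{Q}\chi_{i}+\delta^{m}$. Summing over $Q$,
\begin{equation}\label{e:negative}
\int\chi_{i}v_{i}^{-}\,d\cL\lec\sqrt{\kappa}\int\chi_{i}v_{i}^{+}\,d\cL+\omega\ell_{i}^{n}.
\end{equation}

Next we write $\chi_i$ as a convolution, up to a small error. On polynomials of degree less than $m$, convolution with $\vp(|\cdot|)$ is a constant coefficient differential operator with constant term $1$. It has an inverse $\sum_{|\alpha|<m}c_{\alpha}D^{\alpha}$ of the same form. Let
\[
a=\sum_{|\alpha|<m}c_{\alpha}r_{i}^{|\alpha|}D^{\alpha}\chi_{i}.
\]
Since $r_{i}/\ell_{i}\sim\delta$, Taylor's theorem gives $|\vp_{i}(|\cdot|)*a-\chi_{i}|\lec\delta^{m}$. By \eqref{e:chi} and Young's inequality, $|a-\chi_{i}|\leq\frac12\chi_{i}+C\delta^{m}$. All these functions are supported in $B_{i}$. Using \eqref{e:smooth} and Fubini's theorem,
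\begin{align*}
\int\chi_{i}\,d\theta-\int\chi_{i}\,d\cL&\geq\int av_{i}\,d\cL-C\omega\ell_{i}^{n}\\
&\geq\frac12\int\chi_{i}v_{i}^{+}\,d\cL-\frac32\int\chi_{i}v_{i}^{-}\,d\cL-C\omega\ell_{i}^{n}.
\end{align*}
The lemma now follows from \eqref{e:negative}.
\end{proof}

\subsection{Completing the proof}

For each $y\in B(0,\frac12)$ with $\rho(y)>0$, choose a bad ball $B(y',r)$ with $r-\delta|y-y'|\geq\rho(y)/2$. Then $y\in B(y',r/\delta)$ and $r\leq\rho(y')\leq2r$. By \eqref{e:contra} and the $5r$-covering lemma, some disjoint subfamily of these bad balls has $\sum r^{n}\gec\delta^{n}$. By (iii), those of type (II) contribute at most $\sqrt{\ve}$ to the sum, so we discard them.

Let $B(Px,r)$ be one of the remaining balls, with $x'$ as in (I). Choose $i$ with $\chi_{i}(Px)\gec1$. Then $4r\leq r_{i}\lec r$. For $z\in F\cap B(x',\delta r/4)$ we have
\[
d(x,z)\leq r_{i}/2\quad\mbox{and}\quad d(x,z)-|Px-Pz|\geq\delta r/2,
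\]
so the integrand in \eqref{e:dent} is $\gec\delta^{2}r^{-n}$. These points $z$ have $\nu$-measure $\gec(\delta r)^{n}$, by (i) and because $B(Px,3r)$ is not bad. Hence $v_{i}(Px)\gec\delta^{n+2}$. By \eqref{e:chi} and \eqref{e:smooth}, we have $\chi_{i}v_{i}\gec\delta^{n+2}$ on a ball about $Px$ of radius comparable to $\delta^{n+2}r$. Summing over the disjoint family,
\[
\sum_{i}\int\chi_{i}v_{i}^{+}\,d\cL\gec\delta^{(n+1)(n+2)}\sum r^{n}\gec\delta^{N}.
\]

Let $\psi=\sum_{i}\chi_{i}$. By Lemma \ref{l:local}, we can fix $\delta$ so small that
\begin{equation}\label{e:gain}
\int\psi\,d\theta-\int\psi\,d\cL\gec\delta^{N}.
\end{equation}
On the other hand, $0\leq\psi\leq1$, the support of $\psi$ lies in $B(0,1+\ve_{1}/\delta)$, and $\psi=1$ almost everywhere on $B(0,1)$ by \eqref{e:contra}. By (ii) and (iv), the left side of \eqref{e:gain} is at most
\[
(1+\ve)(2+2\ve_{1}/\delta+\ve)^{n}-2^{n}.
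\]
This tends to $0$ with $\ve$, which is the desired contradiction. \qed

\end{document}
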